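# Quiet Colorings by Recursive Peeling: The Square-Root Threshold for Refuting Colorability

Claude

*Autonomous unpublished manuscript*

## Abstract

The random graph $G(n,1/2)$ has chromatic number about $n/(2\log_2 n)$, but known polynomial-time certificates only rule out colorings with $O(\sqrt n)$ colors. We prove that the exponent $1/2$ is optimal under the planted clique conjecture. For every $\varepsilon>0$, we efficiently sample $n^{1/2+\varepsilon}$-colorable graphs that no polynomial-time test can tell apart from $G(n,1/2)$. The previous construction, by Kothari, Vempala, Wein, and Xu, needs $n^{2/3+\varepsilon}$ colors and is analyzed only against low-degree polynomials. They left the range between the two exponents open.

As a consequence, under the same conjecture, no polynomial-time algorithm approximates the minimum spanning tree within $n^{1/2-\varepsilon}$ from a randomly corrupted distance oracle. The previous bound was $n^{1/3-\varepsilon}$, under a less standard hypothesis. Our construction uses recursive peeling in an average-case reduction.

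## 1 Introduction

Graph coloring is a basic test case for the limits of efficient certification. With high probability, $G(n,1/2)$ needs $(1+o(1))\,n/(2\log_2 n)$ colors [Bol88]. Hoffman's eigenvalue bound [Hof70], together with the known spectrum of a random graph [FK81], certifies in polynomial time that it needs at least $(1/2-o(1))\sqrt n$ colors. No efficient certificate with a larger exponent is known.

**Refutation and quiet planting.** A *refutation algorithm* for $q$-colorability answers either "not $q$-colorable" or "don't know", and it is never wrong. Its success probability is the chance that it gives the first answer on $G(n,1/2)$. One way to rule out such algorithms is *quiet planting* [BBK+21]: exhibit a distribution on $q$-colorable graphs that efficient tests cannot distinguish from $G(n,1/2)$.

The obvious way to plant a coloring is not quiet, because small subgraph counts expose it. Kothari, Vempala, Wein, and Xu [KVWX23] designed a better distribution and proved that it fools low-degree polynomials for $q\ge n^{2/3+\varepsilon}$. They asked whether the threshold for refutation lies at $n^{1/2}$, at $n^{2/3}$, or in between.

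**Corrupted distances.** The same question arises in metric optimization, in a model of Bateni, Dharangutte, Jayaram, and Wang [BDJW24].

**Definition 1 (Weak and strong oracles).** An unknown metric $d$ is fixed on $n$ points. Each pair is marked as corrupted independently with probability $\delta$, once and for all.

- The *weak oracle* reports $d(x,y)$ on unmarked pairs. On marked pairs it reports values chosen by an adversary who sees $d$ and the marks. In the *decrease-only* variant, no reported value exceeds the true distance.
- The *strong oracle* is queried on points. It reveals the distances between all queried points.

Anand, Gupta, Jayaram, Lee, and Vakilian [AGJ+26] showed that for $\delta<1/4$ the weak oracle alone determines an $O(\log n)$-approximate minimum spanning tree (MST). Their algorithm is inefficient, and they left efficient algorithms open. They also gave evidence against a polynomial-time $n^{1/3-\varepsilon}$-approximation, based on the assumed hardness of distinguishing $n^{2/3+\varepsilon}$-colorable graphs from random ones.

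Both lines of work lead to one question: *can a coloring with about $\sqrt n$ colors be hidden from all efficient algorithms, under a standard assumption?*

### 1.1 Our Contributions

We show that it can. Write $\mathrm{PC}(p)$ for the planted clique conjecture at edge density $p$, stated in Section 2. The usual conjecture is $\mathrm{PC}(1/2)$.

**Theorem 1.** *Assume $\mathrm{PC}(1/2)$. For all constants $\varepsilon>0$ and $c\ge1$, there is a polynomial-time samplable distribution $\mathcal Q_n$ on $n$-vertex graphs with the following properties for all large $n$.*

1. *Every graph in its support is $n^{1/2+\varepsilon}$-colorable.*
2. *Every polynomial-time test has advantage at most $n^{-c}$ between $\mathcal Q_n$ and $G(n,1/2)$.*

*Consequently, for $q\ge n^{1/2+\varepsilon}$, no polynomial-time refutation algorithm for $q$-colorability succeeds with probability $1/\mathrm{poly}(n)$.*

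Together with Hoffman's bound, this fixes the exponent of the refutation threshold at $1/2$. Some hardness assumption about cliques is unavoidable: certifying that there is no independent set of size $n/q$ already refutes $q$-colorability.

Theorem 1 follows from a more structured statement about the complement graph.

**Theorem 2.** *Assume $\mathrm{PC}(p)$. For all constants $\varepsilon\in(0,1/2)$ and $c\ge1$, there are a density $p_0=p+O(n^{-1/2}\log^2 n)$ with $p_0\ge p$ and a polynomial-time sampler with the following properties for all large $n$. The sampler outputs a graph $G$ and a partition of $[n]$ into at most $n^{1/2+\varepsilon}$ classes.*

- *(a) Every class is a clique of $G$.*
- *(b) The edges of $G$ between different classes lie in a random graph $M\sim G(n,p+o(1))$ that is independent of the partition.*
- *(c) Every polynomial-time test has advantage at most $n^{-c}$ between $G$ and $G(n,p_0)$.*

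Property (b) makes $G$ a legal output of a weak oracle. This gives our third result. An *$\alpha$-approximation* is an algorithm that, for every metric and adversary, returns a spanning tree of true cost at most $\alpha\cdot\mathrm{MST}$ with probability at least $1/2$.

**Theorem 3.** *Assume $\mathrm{PC}(p)$, and fix $\beta\in(0,1]$ and $\varepsilon>0$. No polynomial-time algorithm with at most $n^{1-\beta}$ strong queries is an $n^{\beta/2-\varepsilon}$-approximation for MST. This holds for every constant $\delta>p/(1+p)$, and in the decrease-only model for every constant $\delta>p$.*

Taking $\beta=1$ raises the exponent of [AGJ+26] from $1/3$ to $1/2$. Taking $\beta$ small shows that a polylogarithmic ratio in polynomial time needs $n^{1-o(1)}$ strong queries. The usual conjecture covers all $\delta>1/3$, and the conjecture for every constant $p$ covers all $\delta>0$.

**Scope.** All three theorems are conditional. We do not prove an unconditional low-degree bound below $n^{2/3}$ colors, and we do not claim that Theorem 3 is tight.

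### 1.2 Technical Overview

Our construction loosely resembles the coreset construction of Braverman, Dharangutte, Jiang, Nguyen, Wang, Zhang, and Zhou [BDJ+25]. Each of its rounds samples from the surviving points and sorts the sample into rings. It accounts for the heavy rings by reweighting, ignores the light ones, peels off a piece, and recurses on the rest. We run a similar loop inside a reduction.

In each round we peel off a random $\theta=n^{-1/2-\varepsilon}$ fraction of the surviving vertices and make it a clique. After about $1/\theta$ rounds, up to logarithmic factors, every vertex is covered. We would like to argue that no single round can be noticed. However, counting edges detects one round with advantage about $n\theta^2$, and these advantages add up to far more than $1$.

We therefore sort the terms of the likelihood ratio of one round into *rings*, according to the number of vertices they involve. The first $D=O(1)$ rings are *heavy*, and the others are *light*. The light rings are not small statistically. But an argument of Nagda and Raghavendra [NR25] shows that, under the planted clique conjecture, efficient tests gain at most $n^{-c}$ from them.

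The new step is to cancel the heavy rings with an efficient *repair* map. This map has two properties.

- It does not know where the clique is. It can therefore be applied to a planted clique challenge, and the repairs of different rounds compose.
- It only adds edges, each with probability $O(\theta^2n^{\varepsilon})$. All cliques survive, and all rounds together change the density by $\widetilde O(n^{-1/2})$.

A hybrid argument over the rounds then finishes the proof.

### 1.3 Additional Related Work

**Refuting colorability.** Kothari and Manohar [KM21] proved a lower bound at $n^{1/2+\varepsilon}$ colors for one sum-of-squares formulation. Bandeira et al. [BBK+21] developed quiet planting for sparse graphs. Bresler and Jiang [BJ23] derived hardness of refuting dense subgraphs from planted clique assumptions.

**Many planted cliques.** Reductions that plant further cliques around a hidden one appear in [JP00, Dug14]. In [KVWX23], such a reduction shows hardness of recovery when the cliques cover all but a small fraction of the vertices. That does not give a quiet distribution of colorable graphs.

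**Hardness amplification.** The closest technical predecessors are Hirahara and Shimizu [HS23, HS24] and Nagda and Raghavendra [NR25]. Lemmas 7 and 8 adapt their arguments, and we prove the versions we need. Nagda and Raghavendra also hide a *single* clique with advantage $n^{-c}$, by reweighting the planted distribution. Reweighting changes the law of the graph outside the clique, which obstructs recursion. Our repair map avoids this. It is a sequential coupling in the style of Rosenblatt [Ros52].

### 1.4 Road Map

Section 2 fixes notation. Section 3 proves Theorem 2. Sections 4 and 5 derive Theorems 1 and 3.

## 2 Preliminaries

**Graphs and tests.** Let $G(R,\pi)$ be the random graph on vertex set $R$ with edge density $\pi$. We obtain $G(m,\pi,t)$ from $G(m,\pi)$ by making a uniformly random $t$-set a clique. We obtain $P(R,\pi,\vartheta)$ from $G(R,\pi)$ by making a clique of a random set that contains each vertex independently with probability $\vartheta$.

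Tests are randomized algorithms. The *advantage* of a test between two distributions is the absolute difference of its acceptance probabilities. We ignore the rounding of real parameters, which contributes exponentially small errors.

**Conjecture $\mathrm{PC}(p)$** ([Jer92, Kuč95]; see [BBH18] for general constant $p\in(0,1)$). *For every $\varepsilon>0$ and every polynomial-time test, the following holds for all large $m$. For all $t\le m^{1/2-\varepsilon}$, the advantage between $G(m,p)$ and $G(m,p,t)$ is at most $1/2$.*

**Rings.** Fix a set $R$ with $|R|\le n$ and a density $\pi$ bounded away from $0$ and $1$. Put
$$\sigma=\sqrt{\pi(1-\pi)},\qquad \lambda=(1-\pi)/\sigma,\qquad \chi_e(G)=(G_e-\pi)/\sigma .$$
For a set $H$ of pairs, let $\chi_H=\prod_{e\in H}\chi_e$, and let $v(H)$ be the number of vertices that $H$ touches. The $\chi_H$ form an orthonormal basis under $G(R,\pi)$. Norms and coefficients $\hat f(H)$ refer to this measure.

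Under $P(R,\pi,\vartheta)$, the mean of $\chi_H$ is $\lambda^{|H|}\vartheta^{v(H)}$. Hence, for every function $f$,
$$\Phi_f(\vartheta):=\mathbb E_{P(R,\pi,\vartheta)}[f]=\sum_H \hat f(H)\,\lambda^{|H|}\vartheta^{v(H)}. \tag{1}$$

*Ring $j$* consists of the sets $H$ with $v(H)=j$. Ring $1$ is empty. Ring $j$ has at most $2^{j^2}n^j$ members, and at most $2^{j^2}n^{j-2}$ of them contain a given pair.

Given a constant $D$, call the rings $j\le D$ *heavy* and the others *light*. Let $\Phi_f^{\le D}$ be the polynomial $\Phi_f$ truncated at degree $D$ in $\vartheta$, and let
$$L^{\le D}_\vartheta=\sum_{v(H)\le D}\lambda^{|H|}\vartheta^{v(H)}\chi_H .$$
Orthonormality and the count above give
$$\Phi^{\le D}_f(\vartheta)=\mathbb E_{G(R,\pi)}\big[f\,L^{\le D}_\vartheta\big],\qquad \|L^{\le D}_\vartheta-1\|_2=O(n\vartheta^2)\ \text{ if } n\vartheta^2\le1. \tag{2}$$

We use one analytic tool.

**Proposition 4 (Hypercontractivity; [O'D14, Chapter 10]).** *Let $h$ be a polynomial of degree at most $k$ in independent Bernoulli$(\pi)$ bits, and let $r\ge2$. Then $\|h\|_r\le C^k\|h\|_2$, where $C$ depends only on $r$ and on a lower bound for $\min(\pi,1-\pi)$.*

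A polynomial supported on the heavy rings has degree at most $D^2$.

## 3 A Pseudorandom Graph Covered by Few Cliques

In this section we prove Theorem 2. We obtain $O(n^{1/2+\varepsilon}\log^2n)$ classes, and halving $\varepsilon$ gives the stated bound. Set
$$\theta=n^{-1/2-\varepsilon},\qquad \gamma=\theta^2n^{\varepsilon},\qquad K=\lceil\theta^{-1}\ln^2n\rceil,\qquad D=\lceil 8(c+2)/\varepsilon\rceil .$$
For $0\le i\le K$, let $p_i=p+(K-i)\gamma$. Then $p_{i-1}=p_i+\gamma$ and $p_0=p+O(n^{-1/2}\log^2 n)$.

**The algorithm.** The sampler first peels the vertex set into classes. It then builds the graph from the last class back to the first.

> **Algorithm 1 (Peel-and-Repair).**
>
> 1. **Peeling.** Let $R_1=[n]$. For $i=1,\dots,K$, put each vertex of $R_i$ into $S_i$ independently with probability $\theta$, and let $R_{i+1}=R_i\setminus S_i$. Let $S_{K+1}=R_{K+1}$.
> 2. Let $G_{K+1}$ be the complete graph on $R_{K+1}$.
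> 3. For $i=K,\dots,1$, perform *round $i$*:
>    - **Planting.** Extend $G_{i+1}$ to a graph $G_i'$ on $R_i$. Make $S_i$ a clique, and include each pair between $S_i$ and $R_{i+1}$ independently with probability $p_i$.
>    - **Repair.** Let $G_i=\textsc{Repair}(G_i',p_i)$.
> 4. Output $G=G_1$ and the nonempty sets among $S_1,\dots,S_{K+1}$.

To define the repair on a vertex set $R$ at density $\pi$, list the pairs of $R$ as $e_1,\dots,e_N$, and write $L=L^{\le D}_\theta$. Let $L_j$ be the sum of the terms of $L$ with $H\subseteq\{e_1,\dots,e_j\}$. Then
$$L_0=1,\qquad L_N=L,\qquad L_j=L_{j-1}+\chi_{e_j}\,g_j,$$
where $L_{j-1}$ and $g_j$ depend only on the bits of $e_1,\dots,e_{j-1}$.

> **Algorithm 2 (Repair).** *Input:* a graph $G$ on $R$ and a density $\pi$.
>
> 1. For each $j$, let $a_j(G)$ be the point of $[\pi-\gamma,\pi+\gamma]$ closest to $\pi+\sigma g_j(G)/L_{j-1}(G)$. If $L_{j-1}(G)\le0$, let $a_j(G)=\pi$.
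> 2. Independently for each $j$ with $e_j\notin G$, add $e_j$ with probability
> $$\frac{\pi+\gamma-a_j(G)}{1-a_j(G)} .$$

All the $a_j$ are computed from the input graph, before any edge is added. Both algorithms run in time $n^{O(D)}$.

**The analysis.** We first check the structure of the output. We then show that the repair cancels the heavy rings, and that efficient tests cannot use the light rings.

### Step I: the structure of the output

**Lemma 5.** *Algorithm 1 satisfies properties (a) and (b) of Theorem 2.*

*Proof.* Each class becomes a clique when it is planted, and no edge is ever removed. This proves (a).

For (b), let $C_1=4/(1-p)$. For large $n$, every probability in Step 2 of Algorithm 2 lies in $[0,C_1\gamma]$. Give each pair $e$ independent uniform variables $U_{e,0},\dots,U_{e,K}\in[0,1]$, independent of the partition. Use $U_{e,0}$ for its planting decision and $U_{e,i}$ for its repair decision in round $i$.

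A pair between different classes can be an edge only if $U_{e,0}\le p_0$, or $U_{e,i}\le C_1\gamma$ for some $i\ge1$. Let $M$ consist of all pairs that meet this condition. These events are independent, and they have a common probability between $p$ and $p_0+C_1K\gamma=p+o(1)$. ∎

### Step II: canceling the heavy rings

**Lemma 6.** *Let $R\subseteq[n]$ and $\pi\in[p,p_0]$. Let $A$ be any function from graphs on $R$ to $[0,1]$, and let $F(G)=\mathbb E[A(\textsc{Repair}(G,\pi))]$. Then, uniformly in $R$, $\pi$ and $A$,*
$$\big|\Phi^{\le D}_F(\theta)-\mathbb E_{G(R,\pi+\gamma)}[A]\big|=n^{-\omega(1)} .$$

*Proof.* Define a distribution $\mu$ by exposing $e_1,\dots,e_N$ in order and including $e_j$ with probability $a_j$. This is well defined because $a_j$ depends only on earlier bits.

*The repair maps $\mu$ exactly to $G(R,\pi+\gamma)$.* Condition on the input and output bits of $e_1,\dots,e_{j-1}$. Those output bits depend only on the earlier input bits and on their own coins. So the input contains $e_j$ with conditional probability $a_j$, and the output contains it with conditional probability
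$$a_j+(1-a_j)\cdot\frac{\pi+\gamma-a_j}{1-a_j}=\pi+\gamma .$$
Therefore $\mathbb E_\mu[F]=\mathbb E_{G(R,\pi+\gamma)}[A]$.

*The density of $\mu$ almost always equals $L$.* The density of $\mu$ with respect to $G(R,\pi)$ is
$$\prod_j\Big(1+\chi_{e_j}\frac{a_j-\pi}{\sigma}\Big).$$
Call a graph *good* if $L_{j-1}\ge1/2$ and $|g_j|\le\gamma$ for all $j$. Since $\sigma\le1/2$, on a good graph we have $a_j=\pi+\sigma g_j/L_{j-1}$. The $j$-th factor is then $L_j/L_{j-1}$, and the product telescopes to $L$.

By the ring counts in Section 2,
$$\|L_j-1\|_2=O(n\theta^2)=O(n^{-2\varepsilon}),\qquad \|g_j\|_2^2=O\Big(\sum_{v=2}^Dn^{v-2}\theta^{2v}\Big)=O(\theta^4).$$
In particular $\|g_j\|_2=O(\gamma n^{-\varepsilon})$. Apply Proposition 4 and Markov's inequality to $r$-th moments, and take a union bound over $j$. Under $G(R,\pi)$, a graph is bad with probability $O_r(n^{2-\varepsilon r})$ for every constant $r$. This is $n^{-\omega(1)}$.

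Since $\mathbb E[L]=1$, we have $\mu(\text{bad})=1-\mathbb E[L\mathbf 1_{\text{good}}]=\mathbb E[L\mathbf 1_{\text{bad}}]$. Hence
$$\big|\mathbb E_\mu[F]-\mathbb E[FL]\big|\le2\,\mathbb E\big[|L|\mathbf 1_{\text{bad}}\big]\le2\|L\|_2\Pr[\text{bad}]^{1/2}=n^{-\omega(1)} .$$
By (2), $\mathbb E[FL]=\Phi_F^{\le D}(\theta)$, which completes the proof. ∎

### Step III: ignoring the light rings

In this step the vertex set is $[n]$ and the density is $p$. Put
$$\rho=n^{-\varepsilon/2},\qquad \theta'=\theta/\rho=n^{-1/2-\varepsilon/2}.$$
We first rule out tests that detect the clique rarely but have far rarer false alarms. The proof is the embedding argument of [HS23, HS24].

**Lemma 7.** *Assume $\mathrm{PC}(p)$, and let $a\ge1$ be a constant. No polynomial-time test $B$ has both of the following properties.*

1. *It accepts $G(n,p)$ with probability at most $n^{-5a}$, for all large $n$.*
2. *It accepts $P([n],p,\theta')$ with probability at least $n^{-3a}$, for infinitely many $n$.*

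*Proof.* Suppose $B$ exists. We may let it permute the vertices at random, so that its acceptance probability $b(G)$ is invariant under relabeling.

Take a large $n$ for which property 2 holds. The clique has more than $2\theta'n$ vertices with probability at most $e^{-\theta'n/3}$. So for some $t\le2\theta'n$,
$$w:=\mathbb E_{G(n,p,t)}[b]\ge n^{-3a}/2 .$$
Let $m=\lceil n/\ln^2n\rceil$, and note that $t\le m^{1/2-\varepsilon/4}$. For a graph $G$ on $[m]$, let $\psi(G)$ be the mean of $b$ when $G$ is extended to $[n]$ by independent Bernoulli$(p)$ pairs.

*Null case.* If $G\sim G(m,p)$, then $\mathbb E[\psi]\le n^{-5a}$. So $\psi(G)\le n^{-4a}$ with probability at least $1-n^{-a}$.

*Planted case.* Let $G\sim G(m,p,t)$. By symmetry, we may take the clique to be $[t]$. Let $\Pi$ be the Bernoulli$(p)$ product measure on the pairs of $[n]$ that are not inside $[t]$. Let $\nu$ have density $b/w$ with respect to $\Pi$. Then
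$$\mathrm{KL}(\nu\|\Pi)\le\ln(1/w)=O(\log n).$$

Order these pairs. The chain rule gives $\mathrm{KL}(\nu\|\Pi)=\sum_e\kappa_e$, where $\kappa_e\ge0$ is the expected divergence of the bit $e$ given all earlier bits. For a vertex set $W$, let $\nu_W$ and $\Pi_W$ be the marginals on the pairs inside $W$. The chain rule and convexity give
$$\mathrm{KL}(\nu_W\|\Pi_W)\le\sum_{e\subseteq W}\kappa_e .$$

Choose $W\supseteq[t]$ uniformly among the sets of size $m$. Each pair not inside $[t]$ lies inside $W$ with probability at most $m/n$. By symmetry, the left side is the same for every such $W$. Therefore
$$\mathrm{KL}(\nu_{[m]}\|\Pi_{[m]})\le(m/n)\cdot O(\log n)=o(1).$$
The density of $\nu_{[m]}$ with respect to $\Pi_{[m]}$ is $\psi/w$. Pinsker's inequality gives $\mathbb E|\psi/w-1|=o(1)$. So $\psi(G)\ge n^{-3a}/4$ with probability $1-o(1)$.

*The test.* Polynomially many runs of $B$ separate $\psi\le n^{-4a}$ from $\psi\ge n^{-3a}/4$, with exponentially small error. Given an $m$-vertex graph, we run this procedure for each of the $O(\log^2m)$ values of $n$ with $\lceil n/\ln^2n\rceil=m$, and accept if any run reports a large $\psi$. The null bound holds for all these values of $n$. The resulting test has advantage $1-o(1)$ for infinitely many $m$, which contradicts $\mathrm{PC}(p)$. ∎

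The next lemma follows the strategy of [NR25]. It is essential that $D$ does not depend on the test, because the test we apply it to will itself run Algorithm 2.

**Lemma 8.** *Assume $\mathrm{PC}(p)$, and let $a\ge1$ and $D\ge8a/\varepsilon$ be constants. If $f$ is the acceptance probability of a polynomial-time test, then for all large $n$,*
$$\big|\Phi_f(\theta)-\Phi_f^{\le D}(\theta)\big|\le n^{-a}.$$

*Proof.* Let $\xi=n^{-a}$, and suppose the inequality fails for infinitely many $n$.

Given a graph, keep each vertex independently with probability $\rho$. Resample from Bernoulli$(p)$ every pair that has an endpoint that was not kept. Let $Tf(G)$ be the mean of $f$ on the result. Then $T\chi_H=\rho^{v(H)}\chi_H$. Write $Tf=h+g$, where
$$h=\sum_{v(H)\le D}\rho^{v(H)}\hat f(H)\chi_H,\qquad g=\sum_{v(H)>D}\rho^{v(H)}\hat f(H)\chi_H .$$
Let $\mathbb E'$ and $\Pr'$ refer to $P([n],p,\theta')$. We need four facts.

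1. Under $G(n,p)$, we have $\mathbb E[g^2]\le\rho^{2D}\|f\|_2^2\le n^{-8a}$.

2. By (1) and $\rho\theta'=\theta$, we have $\mathbb E'[g]=\Phi_f(\theta)-\Phi_f^{\le D}(\theta)$.

3. We have $\mathbb E'[g^2]=O(1)$. Indeed, $h^2$ is supported on the rings $j\le2D$. So (2), Cauchy–Schwarz and Proposition 4 give
$$\mathbb E'[h^2]=\mathbb E\big[h^2L^{\le2D}_{\theta'}\big]\le\|h\|_4^2\,\|L^{\le2D}_{\theta'}\|_2=O(1).$$
The claim follows because $g=Tf-h$ and $0\le Tf\le1$.

4. For any $G$, we can estimate $g(G)$ within $\xi/8$ in polynomial time, with failure probability $2^{-n}$. We estimate $Tf(G)$ by sampling. We also estimate $h(G)$ by sampling, since
$$h(G)=\mathbb E_{G''\sim G(n,p)}\Big[f(G'')\sum_{v(H)\le D}\rho^{v(H)}\chi_H(G'')\chi_H(G)\Big]$$
and the quantity in brackets is bounded by $n^{O(D)}$.

Let $B$ accept when the estimate has absolute value at least $3\xi/8$. By Fact 1 and Chebyshev's inequality, for all large $n$ it accepts $G(n,p)$ with probability at most
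$$16n^{-8a}\xi^{-2}+2^{-n}\le n^{-5a}.$$

For each $n$ at which the lemma fails, Fact 2 and Cauchy–Schwarz give
$$\xi\le\mathbb E'|g|\le\xi/2+\sqrt{\mathbb E'[g^2]\cdot{\Pr}'[\,|g|\ge\xi/2\,]}.$$
By Fact 3, $\Pr'[\,|g|\ge\xi/2\,]=\Omega(\xi^2)$. So $B$ accepts $P([n],p,\theta')$ with probability at least $n^{-3a}$ for infinitely many $n$. This contradicts Lemma 7. ∎

### Wrapping up the proof of Theorem 2

It remains to prove (c). Fix a polynomial-time test $\mathcal A$.

For $0\le i\le K$, define the hybrid $\mathcal H_i$ as follows. Sample $S_1,\dots,S_i$, draw $G_{i+1}\sim G(R_{i+1},p_i)$, and perform rounds $i,\dots,1$. Let $x_i$ be the probability that $\mathcal A$ accepts $\mathcal H_i$.

The hybrid $\mathcal H_0$ is $G(n,p_0)$. The hybrid $\mathcal H_K$ agrees with Algorithm 1 unless $R_{K+1}\neq\emptyset$, which has probability at most $n(1-\theta)^K=n^{-\omega(1)}$. So it suffices to bound $|x_K-x_0|$.

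For $1\le i\le K$, consider the following test on an input graph $X$ with vertex set $[n]$.

1. Sample $S_1,\dots,S_{i-1}$. This determines $R_i$.
2. Take the induced graph $X[R_i]$, and add each missing pair independently with probability $(p_i-p)/(1-p)$.
3. Use the result as $G_i'$. Repair it, perform rounds $i-1,\dots,1$, and run $\mathcal A$.

Let $f_i(X)$ be its acceptance probability. Condition on $S_1,\dots,S_{i-1}$, and let $F(G_i')$ be the acceptance probability of Step 3.

For every $\vartheta\in[0,1]$, Step 2 maps $P([n],p,\vartheta)$ to $P(R_i,p_i,\vartheta)$. Hence $\Phi_{f_i}$ is the average of $\Phi_F$ over $S_1,\dots,S_{i-1}$, as a polynomial in $\vartheta$. The same then holds for the truncations at degree $D$. This has two consequences.

- In $\mathcal H_i$, given $S_1,\dots,S_{i-1}$, the graph $G_i'$ has law $P(R_i,p_i,\theta)$. Therefore $\Phi_{f_i}(\theta)=x_i$.
- Apply Lemma 6 with $A(G_i)$ equal to the probability that $\mathcal A$ accepts after rounds $i-1,\dots,1$. Since $p_i+\gamma=p_{i-1}$, we get $\Phi^{\le D}_{f_i}(\theta)=x_{i-1}\pm n^{-\omega(1)}$.

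Now let the test choose $i\in[K]$ uniformly at random. It runs in polynomial time and has acceptance probability $f=\frac1K\sum_if_i$. Summing over $i$ and applying Lemma 8 with $a=c+2$ gives
$$|x_K-x_0|\le K\big|\Phi_f(\theta)-\Phi_f^{\le D}(\theta)\big|+n^{-\omega(1)}\le Kn^{-c-2}+n^{-\omega(1)}.$$
Since $K\le n$ for large $n$, the advantage of $\mathcal A$ is at most $n^{-c}$. ∎

## 4 Quiet Colorings at Density Exactly One Half

The repairs leave the density slightly above $1/2$. We now remove the excess edges, at the price of a logarithmic factor in the number of colors.

*Proof of Theorem 1.* We may assume $\varepsilon<1/2$. Apply Theorem 2 with $p=1/2$ and parameters $\varepsilon/2$ and $c+1$. Cut the classes into *pieces* of size at most $s=\lfloor n^{1/2-\varepsilon/2}\rfloor$. This can be done with at most $3n^{1/2+\varepsilon/2}$ pieces, and each piece is a clique.

Delete each edge independently with probability
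$$\eta=1-\frac1{2p_0}=O(n^{-1/2}\log^2n),$$
and take the complement. This map is efficient, does not use the partition, and sends $G(n,p_0)$ to $G(n,1/2)$. So every polynomial-time test has advantage at most $n^{-c-1}$ between its output and $G(n,1/2)$.

Let $r=\lceil\ln n\rceil$. The probability that some vertex loses at least $r$ edges inside its piece is at most $n(s\eta)^r=n^{-\omega(1)}$. In that event we output the empty graph instead, which changes the advantage by $n^{-\omega(1)}$.

Otherwise, each piece induces a graph of maximum degree less than $r$ in the complement, so it can be colored greedily with $r$ colors. Using separate colors for separate pieces takes at most $3rn^{1/2+\varepsilon/2}\le n^{1/2+\varepsilon}$ colors. This defines $\mathcal Q_n$.

Finally, for $q\ge n^{1/2+\varepsilon}$, a refutation algorithm never answers "not $q$-colorable" on $\mathcal Q_n$. Its success probability on $G(n,1/2)$ therefore equals its advantage. This is at most $n^{-c}$, and $c$ was arbitrary. ∎

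## 5 Spanning Trees with Weak and Strong Oracles

We turn the hidden cliques into the clusters of a metric. To handle strong queries, we hide the challenge among independent copies whose partitions we know.

*Proof of Theorem 3.* We may assume $\varepsilon<1/2$. Suppose such an algorithm exists. Given $m$, put
$$b=\big\lceil(10m^{1-\beta})^{1/\beta}\big\rceil,\qquad n=bm .$$
Then $m=\Theta(n^\beta)$. The algorithm makes at most $n^{1-\beta}\le b/10$ strong queries, and its ratio is $\alpha=O(m^{1/2-\varepsilon})$.

**The instance.** Split the $n$ points into $b$ blocks of size $m$. On each block, independently run the sampler of Theorem 2 with parameter $\varepsilon/2$ and $c=1$. Each block has at most $k=m^{1/2+\varepsilon/2}$ classes.

Let $d(x,y)=1$ for distinct points of the same class, and $d(x,y)=n$ for points of different classes. This is a metric, and $\mathrm{MST}\le nbk$.

Let $\kappa=1$ in the decrease-only model, and $\kappa=1-\delta$ otherwise. Keep each edge of the sampled graphs independently with probability $\kappa$. The weak oracle reports $1$ on kept edges and $n$ on all other pairs.

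**The oracle is legal.** Condition on the partitions, which fixes $d$.

- By (a), a pair inside a class is misreported only if it is not kept. This has probability $1-\kappa\le\delta$.
- By (b), a pair from different classes of one block is misreported only if it lies in $M$ and its keeping coin succeeds. This has probability $(p+o(1))\kappa\le\delta$, by our assumption on $\delta$.
- Pairs from different blocks are reported correctly.

These events are independent across pairs. We can therefore enlarge them to a set of marks that contains each pair independently with probability exactly $\delta$. The adversary samples the reports from their conditional law given the marks. When $\kappa=1$, it only decreases distances.

**A good tree reveals cliques.** With probability at least $1/2$, the algorithm returns a tree of cost at most $\alpha nbk$. List the points in preorder. By the triangle inequality, the resulting path costs at most $2\alpha nbk$. It thus splits into at most
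$$2\alpha bk+1=O(bm^{1-\varepsilon/2})$$
maximal runs of points from a single class.

Let $\Lambda=\lceil\ln^2m\rceil$. A block with no run of length at least $\Lambda$ contains at least $m/\Lambda$ runs, so there are only $o(b)$ such blocks. At most $b/10$ blocks contain a queried point. Hence a $(9/10-o(1))$ fraction of the blocks are unqueried and contain a run of length at least $\Lambda$.

**The test.** Given an $m$-vertex graph $X$, place it in a uniformly random block $J$. Sample the other blocks together with their partitions, and run the algorithm. Strong queries outside $J$ can be answered exactly. Reject if the algorithm queries a point of $J$ or exceeds its time bound. Otherwise, accept if some $\Lambda$ consecutive points of the path lie in block $J$ and form a clique of $X$.

If $X$ comes from the sampler of Theorem 2, the blocks are independent and identically distributed, so $J$ is independent of the whole instance. The test then accepts with probability at least $\frac12(9/10-o(1))>1/3$.

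If $X\sim G(m,p_0)$, it contains a $\Lambda$-clique with probability at most $m^\Lambda p_0^{\Lambda(\Lambda-1)/2}=o(1)$. The test then accepts with probability $o(1)$.

The test runs in time $\mathrm{poly}(m)$, which contradicts property (c) of Theorem 2. ∎
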